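\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}

\title{Uniqueness and attraction of self-similar solutions to coagulation equations with product kernels and slowly varying kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the scaling hypothesis for Smoluchowski's coagulation equation with kernels that are not solvable.
For the product kernel $(s\hat s)^{\lambda/2}$, we prove that the self-similar profile of a given mass is unique for every $\lambda\in(0,1)$.
For small $\lambda$, we prove that it attracts every solution of finite mass.
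The second result holds for all homogeneous kernels with power-law bounds and small logarithmic derivatives, and for these we also determine the domains of attraction of fat-tailed profiles.
The proofs use a positivity property of the Bernstein transform, a weighted $L^1$ stability estimate, and a lower bound on collision rates that is uniform as the homogeneity vanishes.
\end{abstract}

\tableofcontents

\section{Introduction}

Smoluchowski's coagulation equation models a population of clusters that grow by merging in pairs.
The main prediction about its large time behavior is that the population forgets its initial state: after rescaling, the size distribution should approach a profile that depends only on the collision rates.
We refer to Aldous \cite{Ald} and to Banasiak, Lamb and Lauren\c{c}ot \cite{BLL} for background.

For a few special rates, the Bernstein transform turns the equation into a local one.
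Menon and Pego \cite{MP} used this to classify the scaling limits for the constant, additive and multiplicative kernels.
Tran and Van \cite{TV} added constant fragmentation to the multiplicative kernel and obtained a singular Hamilton-Jacobi equation.
Their approach led to results on large time behavior \cite{MTV} and to the identification of the critical mass \cite{Van}.
All of these works need the transformed equation to close.

Our aim is to prove uniqueness and attraction of self-similar solutions when it does not close.
The model case is the product kernel $(s\hat s)^\alpha$, which interpolates between the constant and the multiplicative kernels.

\subsection{The coagulation equation}
Let $c_t(ds)$ be the number of clusters with size in $ds$ at time $t$.
The kernel $a(s,\hat s)>0$ is symmetric and homogeneous of degree $\lambda<1$.
In weak form, the equation is
\begin{equation}\label{eq:C}
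\frac{d}{dt}\int\phi\,dc_t=\frac12\iint a(s,\hat s)\,\Delta\phi(s,\hat s)\,c_t(ds)\,c_t(d\hat s),
\end{equation}
where $\Delta\phi(s,\hat s)=\phi(s+\hat s)-\phi(s)-\phi(\hat s)$.
Integrals without limits are over $(0,\infty)$.
We write $m_k(\mu)=\int s^k\mu(ds)$, and call $m_1$ the mass.
The discrete equation is the case of measures supported on the integers.

For $T,\ell>0$, define $\cR_{T,\ell}\mu$ by
\[
\int\phi\,d(\cR_{T,\ell}\mu)=T\ell^\lambda\int\phi(s/\ell)\,\mu(ds).
\]
If $c_t$ solves \eqref{eq:C}, then so does $t\mapsto\cR_{T,\ell}c_{Tt}$.
A solution of constant mass is self-similar when $f=\cR_{t,t^{1/(1-\lambda)}}c_t$ does not depend on $t$. In that case
\begin{equation}\label{eq:profile}
\int(s\phi'-\phi)\,df=\frac{1-\lambda}{2}\iint a\,\Delta\phi\,df\,df.
\end{equation}
A \emph{finite-mass profile} is a positive measure $f$ with $0<m_1(f)<\infty$ that satisfies \eqref{eq:profile} for all $\phi\in C^2([0,\infty))$ with $\phi(0)=0$ and $\phi,\phi',\phi''$ bounded.

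\subsection{The Bernstein transform}
Let $F(x,t)=\int(1-e^{-xs})\,c_t(ds)$. For $a=(s\hat s)^\alpha$, equation \eqref{eq:C} gives
\[
\partial_tF+\frac12\Big(\int s^\alpha(1-e^{-xs})\,c_t(ds)\Big)^2=0.
\]
When $\alpha=1$, the bracket equals $m_1-\partial_xF$, and we recover the coagulation part of the equation in \cite{TV}.
When $0<\alpha<1$, the bracket is a fractional derivative of $F$ whose integral kernel changes sign.
The comparison arguments of \cite{TV} then do not apply, and we use integral estimates instead.

Besides $F$, we work with two functions attached to a measure $\mu$:
\[
V_\mu(s)=\int p\,e^{-p/s}\mu(dp),\qquad N_\mu(s)=\int\min\{s,p\}\,\mu(dp).
\]
The first is the derivative of the Bernstein transform at $x=1/s$.
The second is concave and determines $\mu$, since $N_\mu''=-\mu$.
For $\mu=c_t$ we write $V(s,t)$ and $N(s,t)$.

\subsection{The scaling hypothesis}
The conjecture has three parts: a profile of given mass exists, it is unique, and it attracts all solutions of that mass.
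Existence was proved for the standard families of kernels by Fournier and Lauren\c{c}ot \cite{FL05} and by Escobedo, Mischler and Rodriguez Ricard \cite{EMR}.
Profiles with fat tails were constructed in \cite{NV13,NTVa}.

Much less is known about the other two parts.
Uniqueness holds for perturbations of the constant kernel of homogeneity zero \cite{NTVb,Th17,Th19}, and for $(s\hat s)^\alpha$ with $\alpha<0$ \cite{Lau}.
To our knowledge, Throm has also obtained it for sum kernels of small homogeneity.
There are partial results in \cite{CM}.
Apart from the solvable kernels, the closest earlier result on attraction is that of Ca\~nizo and Throm \cite{CT}, for small bounded perturbations of the constant kernel.

Suppose that $a(s,\hat s)$ is comparable to $s^\alpha\hat s^\beta$ for $s\le\hat s$.
Van Dongen and Ernst \cite{vDE} distinguish classes I, II and III, according to whether $\alpha>0$, $\alpha=0$ or $\alpha<0$.
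Class I is delicate because large clusters absorb small ones slowly, so that all small scales remain active.
For the product kernel, McLeod, Niethammer and Vel\'azquez \cite{MNV} found by formal asymptotics that the profile oscillates strongly near the origin when $\lambda$ is small.
The limit $\lambda\to0$ is therefore singular.
Rigorous bounds on these profiles are in \cite{NV11}.
We know of no earlier uniqueness or attraction theorem for a product kernel with $0<\lambda<1$.

\subsection{Main results}
Our first theorem requires no smallness.

\begin{theorem}\label{thm:unique}
Let $a(s,\hat s)=(s\hat s)^\alpha$ with $0<\alpha<\frac12$.
For every $m>0$ there is exactly one finite-mass profile of mass $m$.
\end{theorem}

Existence is due to \cite{FL05}. Uniqueness is proved in Section \ref{S:unique}.

For attraction we consider general symmetric kernels $a\in C^2((0,\infty)^2)$, homogeneous of degree $\lambda=\alpha+\beta$, such that
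\begin{gather}
M^{-1}s^\alpha\hat s^\beta\le a(s,\hat s)\le Ms^\alpha\hat s^\beta\quad\text{for }s\le\hat s,\qquad\text{with }\beta\ge0\text{ if }\alpha>0,\tag{A1}\label{A1}\\
|s\,\partial_sa|+|s^2\partial_s^2a|\le\eps\,a.\tag{A2}\label{A2}
\end{gather}
These conditions imply $|\alpha|,|\beta|\le\eps$.
They hold with $M=4$ and small $\eps$ for
\[
(s\hat s)^\alpha,\qquad s^\alpha\hat s^\beta+s^\beta\hat s^\alpha,\qquad(s+\hat s)^\beta,\qquad(s^\alpha+\hat s^\alpha)(s^\beta+\hat s^\beta),
\]
whenever the exponents are small, of either sign.
They also hold for any sufficiently small positive power of a kernel that satisfies them with arbitrary constants.

Set $\kappa=1/(10M)$.
Let $\cM$ be the set of positive Radon measures on $(0,\infty)$ with $m_\kappa<\infty$.
It contains every finite measure of finite mass.
Convergence in $\cM$ means convergence of $s^\kappa\mu(ds)$ against all bounded continuous functions on $(0,\infty)$.
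A \emph{solution} on a time interval is a family $c_t\in\cM$, with $m_\kappa(c_t)$ locally bounded, that satisfies the time-integrated form of \eqref{eq:C} for all bounded Lipschitz $\phi$ with $\phi(0)=0$.
Solutions exist for all data in $\cM$ by Lemma \ref{lem:compact}.

\begin{theorem}\label{thm:attract}
For every $M\ge1$ there are $\eps_0,\nu>0$ with the following property.
If {\rm\eqref{A1}--\eqref{A2}} hold with $\eps\le\eps_0$, there is a finite-mass profile $f_1$ of mass one that attracts all solutions of finite mass.
More precisely, every solution on $[0,\infty)$ with $m=m_1(c_0)\in(0,\infty)$ conserves mass, and
\begin{equation}\label{eq:conv}
\lim_{t\to\infty}\frac1m\int\psi\Big(\frac{s}{(mt)^{1/(1-\lambda)}}\Big)\,s\,c_t(ds)=\int\psi(s)\,s\,f_1(ds)
\end{equation}
for every bounded continuous $\psi$.
If $m_{3/2}(c_0)<\infty$ and $\psi\in C_c^2((0,\infty))$, the error in \eqref{eq:conv} is $O(t^{-\nu})$.
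\end{theorem}

Thus the scaling hypothesis holds for all the kernels listed above with small exponents.
They include unbounded kernels, all three classes, and both signs of the homogeneity.
The next theorem extends the description of domains of attraction in \cite{MP} to these kernels.

\begin{theorem}\label{thm:tails}
Under the assumptions of Theorem \ref{thm:attract}, let $\rho\in[1/M,1]$ and $L(t)=t^{1/(\rho-\lambda)}$.
\begin{itemize}
\item[\rm(i)] There is exactly one solution on $(0,\infty)$ such that $N(s,t)\to s^{1-\rho}$ as $t\to0$ for all $s>0$.
It is self-similar, that is, $f_\rho=\cR_{t,L(t)}c_t$ does not depend on $t$.
\item[\rm(ii)] Let $c$ be a solution on $[0,\infty)$.
There is a continuous function $\ell(t)\to\infty$ with $\cR_{t,\ell(t)}c_t\to f_\rho$ in $\cM$ if and only if $N(\cdot,0)$ is regularly varying at infinity with index $1-\rho$.
In that case, any $\ell(t)\to\infty$ with $t\,\ell^{\lambda-1}N(\ell,0)\to1$ may be used.
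\end{itemize}
\end{theorem}

Theorems \ref{thm:attract} and \ref{thm:tails} are proved in Section \ref{S:large}.
Section \ref{S:apriori} contains a priori bounds.
Section \ref{S:stab} shows that a weighted $L^1$ distance between the functions $N$ of two solutions decays, provided that clusters of all small sizes collide often enough.
Section \ref{S:ss} proves this lower bound on the collision rate for self-similar solutions, which is the main difficulty in class I.

We end the introduction with three comments on scope and sources.
\begin{itemize}
\item The constant $\eps_0$ is small and we do not compute it.
For product kernels whose exponent is not small, we prove uniqueness of the profile but not attraction.
\item Theorem \ref{thm:attract} does not contain the result of \cite{CT}, since we assume bounds on derivatives of the kernel and obtain weak convergence.
\item Our distance is a weighted form of Zolotarev's metric of order two \cite{Zol}.
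Related distances were used for well-posedness in \cite{FL06}, and contraction in Laplace norms for solvable kernels is in \cite{CLT}.
The construction of profiles as fixed points of the rescaled flow follows \cite{EMR,FL05}.
\end{itemize}

\section{Uniqueness of the profile for product kernels}\label{S:unique}
In this section $a=(s\hat s)^\alpha$, with $0<\alpha<\frac12$ and $\lambda=2\alpha$. Let
\[
\chi(z)=\frac{1-e^{-z}}z,\qquad\omega(z)=-\chi'(z)=\int_0^1re^{-rz}\,dr.
\]
Then $\chi(z)\le z^{-\gamma}$ for $0\le\gamma\le1$, and $0<\omega(z)\le\min\{1,z^{-2}\}$.
For a finite-mass profile $f$ and $x>0$, set
\[
P(x)=\int s^{1+\alpha}\chi(xs)\,f(ds),\qquad Q(x)=\int s^2\omega(xs)\,f(ds).
\]
Both are finite. The function $P$ is $C^1$, decreasing, and tends to $0$ at infinity.
Take $\phi(s)=1-e^{-xs}$ in \eqref{eq:profile} and divide by $-x^2$. This gives
\begin{equation}\label{eq:PQ}
Q=\frac{1-\lambda}2P^2.
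\end{equation}

\begin{lemma}\label{lem:m2}
Every finite-mass profile has $m_2(f)<\infty$.
\end{lemma}
\begin{proof}
Suppose that $m_k(f)<\infty$ for some $k\in[1,1+\alpha]$.
Then $P(x)\le m_k\,x^{k-1-\alpha}$, so $Q(x)\le Cx^{2k-2-\lambda}$ by \eqref{eq:PQ}.
Hence $\int_0^1Q(x)x^{1-j}dx<\infty$ for $1\le j<2k-\lambda$. For $s\ge1$,
\[
\int_0^1s^2\omega(xs)x^{1-j}\,dx\ge s^j\int_0^1\omega(z)z^{1-j}\,dz,
\]
and therefore $m_j(f)<\infty$.
Since $2k-\lambda\ge k+(1-\lambda)$, finitely many steps starting from $k=1$ give $m_{1+\alpha}(f)<\infty$.
Then $P$ and $Q$ are bounded, and $m_2(f)=2Q(0+)<\infty$.
\end{proof}

The following positivity property takes the place of a comparison principle.

\begin{lemma}\label{lem:positive}
Let $h\ne0$ be a real signed measure with $\int s^{(3+\alpha)/2}|h|(ds)<\infty$, and let
\[
A(x)=\int s^2\omega(xs)\,h(ds),\qquad B(x)=\int s^{2+\alpha}\omega(xs)\,h(ds).
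\]
Then $AB$ is integrable and $\int AB\,dx>0$.
\end{lemma}
\begin{proof}
The functions $x^{(1-\alpha)/2}A$ and $x^{(1+\alpha)/2}B$ are multiplicative convolutions of the finite measure $s^{(3+\alpha)/2}h$ with $x^{(1\mp\alpha)/2}\omega(x)$.
They therefore belong to $L^1\cap L^2(dx/x)$.
The Mellin transform of $\omega$ is
\[
\int\omega(x)x^{z-1}\,dx=\frac{\Gamma(z)}{2-z},\qquad0<\operatorname{Re}z<2.
\]
Put $z=\frac{1-\alpha}2+i\xi$ and $H(\xi)=\int s^{(3+\alpha)/2+i\xi}h(ds)$.
The Mellin transform of $A$ at $z$ is $\frac{\Gamma(z)}{2-z}\overline{H(\xi)}$, and that of $B$ at $1-z$ is $\frac{\Gamma(1-z)}{1+z}H(\xi)$.
Parseval's identity and the reflection formula give
\[
\int AB\,dx=\frac12\int_{\mathbb R}\operatorname{Re}\Big[\frac1{(2-z)(1+z)\sin\pi z}\Big]\,|H(\xi)|^2\,d\xi.
\]
Now
\begin{align*}
\sin\pi z&=\cos\tfrac{\pi\alpha}2\cosh\pi\xi+i\sin\tfrac{\pi\alpha}2\sinh\pi\xi,\\
(2-z)(1+z)&=\tfrac{9-\alpha^2}4+\xi^2+i\alpha\xi.
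\end{align*}
Both numbers have argument in $(-\frac\pi4,\frac\pi4)$, so the real part above is positive.
Finally, $H$ is continuous and not identically zero.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:unique}}]
The map $\cR_{1,\ell}$ sends profiles to profiles and multiplies $m_k$ by $\ell^{\lambda-k}$.
A profile exists by \cite{FL05}, and hence one exists for every mass.

Let $f$ and $g$ be profiles of the same mass.
By Lemma \ref{lem:m2}, we can choose $\ell$ so that $\tilde f=\cR_{1,\ell}g$ satisfies $m_{1+\alpha}(\tilde f)=m_{1+\alpha}(f)$.
Let $\tilde P,\tilde Q$ correspond to $\tilde f$, and let $G=P-\tilde P$.
Then $G$ vanishes at $0$ and at infinity.

For $h=f-\tilde f$, the functions in Lemma \ref{lem:positive} are $A=Q-\tilde Q$ and $B=-G'$.
By \eqref{eq:PQ} and an integration by parts,
\[
\int AB\,dx=-\frac{1-\lambda}2\int(P+\tilde P)\,GG'\,dx=\frac{1-\lambda}4\int(P+\tilde P)'\,G^2\,dx\le0.
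\]
Lemma \ref{lem:positive} forces $h=0$.
Thus $f=\cR_{1,\ell}g$, and equality of the masses gives $\ell=1$.
\end{proof}

\section{A priori estimates}\label{S:apriori}
From now on, \eqref{A1}--\eqref{A2} hold with $\eps\le\kappa/10$.
We fix $\rho\in[1/M,1]$ and $L(t)=t^{1/(\rho-\lambda)}$. Note that $\kappa\le\rho/10$ and $|\lambda|\le\rho/50$.
Constants denoted by $C$ depend only on $M$, unless another dependence is shown.
With $\langle s\rangle=\max\{s,1/s\}$, assumption \eqref{A1} gives
\begin{gather}
M^{-1}\langle p\rangle^{-\eps}\langle q\rangle^{-\eps}\le a(p,q)\le M\langle p\rangle^\eps\langle q\rangle^\eps,\label{eq:a1}\\
a(p,q)\min\{p,p^\kappa\}\le M(pq)^\kappa\qquad\text{for }p\le q.\label{eq:a2}
\end{gather}

\subsection{Existence and compactness}
By \eqref{eq:a2}, every test function satisfies $a|\Delta\phi|\le C(\phi)(pq)^\kappa$.
If $\phi$ is concave and nondecreasing with $\phi(0)=0$, then $0\le-\Delta\phi(p,q)\le\phi(p)$ for $p\le q$.
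By truncation and dominated convergence, \eqref{eq:C} therefore extends to all such $\phi$ that are bounded by a multiple of $\min\{s,s^\kappa\}$, and $\int\phi\,dc_t$ is nonincreasing.
In particular $N(s,t)$ is nonincreasing in $t$, and so is
\[
m_\kappa(c_t)=\kappa(1-\kappa)\int N(s,t)s^{\kappa-2}\,ds.
\]

\begin{lemma}\label{lem:compact}
Let $c^n$ be solutions on $[t_0,\infty)$ with $N^n(\cdot,t_0)\le\Psi$, where $\int\Psi s^{\kappa-2}ds<\infty$.
Then a subsequence converges in $\cM$, at every time, to a solution.
Moreover, solutions are continuous in time with values in $\cM$, and every $\mu\in\cM$ is the initial datum of a global solution.
\end{lemma}
\begin{proof}
We have $N^n(\cdot,t)\le\Psi$ for all $t\geq t_0$.
The integral of $\min\{s,p\}s^{\kappa-2}$ over $s\le p$ is at least $p^\kappa$, and so is its integral over $s\ge p$. Hence
\[
\int_{p\notin(1/R,R)}p^\kappa\,c^n_t(dp)\le\int_{s\notin(1/R,R)}\Psi(s)s^{\kappa-2}\,ds.
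\]
So the measures $p^\kappa c^n_t$ are bounded and tight, uniformly in $n$ and $t$.
For each test function, the maps $t\mapsto\int\phi\,dc_t^n$ are uniformly Lipschitz.
The theorems of Prokhorov and Arzel\`a-Ascoli give a convergent subsequence.
We can pass to the limit in \eqref{eq:C} because $a\,\Delta\phi/(pq)^\kappa$ is bounded and continuous.
The same tightness gives continuity in time.

For existence, use the kernel $\min\{a,n\}$ and the restriction of $\mu$ to $[1/n,n]$.
A bounded kernel and a finite initial measure give a global solution (see \cite{Nor}).
The argument above applies with $\Psi=N_\mu$.
\end{proof}

\subsection{Small clusters}
Testing \eqref{eq:C} with $pe^{-p/s}$ gives
\begin{equation}\label{eq:V}
-\partial_tV(s,t)=\iint a(p,q)\,pe^{-p/s}(1-e^{-q/s})\,c_t(dp)\,c_t(dq).
\end{equation}

\begin{lemma}\label{lem:small}
There is $B\ge1$, depending only on $M$, such that every solution on $[0,\infty)$ satisfies
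\begin{equation}\label{eq:Vbound}
V(s,t)\le Bs^{1-\lambda}/t\qquad\text{for all }s>0
\end{equation}
at all times $t>0$.
If a solution on $[t_0,\infty)$ satisfies \eqref{eq:Vbound} at $t=t_0>0$, then it does so at all later times.
\end{lemma}
\begin{proof}
Let $g(r)=(re^{-r}(1-e^{-r}))^{1/2}$, so that $\langle r\rangle^{-\eps}g(r)\ge C^{-1}r(e^{-r}-e^{-2r})$.
Symmetrize \eqref{eq:V}, and use the arithmetic-geometric mean inequality and \eqref{eq:a1}. We obtain
\[
-\partial_tV\ge\frac{s^{1+\lambda}}M\Big(\int\langle p/s\rangle^{-\eps}g(p/s)\,c_t(dp)\Big)^2\ge\frac{s^{\lambda-1}}C\big(V(s,t)-V(s/2,t)\big)^2.
\]
For $\eta>0$, let $\bar V=Bs^{1-\lambda}/t+\eta s^{3/4}$.
Since $V\le m_\kappa s^{1-\kappa}$, on a bounded time interval we have $V<\bar V$ for small $s$, for large $s$, and near the initial time.

Suppose that $V$ first touches $\bar V$ at $(s,t)$.
Then $V(s/2,t)\le2^{-3/4}V(s,t)$, and so
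\[
\partial_tV(s,t)\le-C^{-1}B^2s^{1-\lambda}t^{-2}<\partial_t\bar V(s,t)
\]
if $B$ is large. This is a contradiction. Now let $\eta\to0$.
\end{proof}

Since $c_t((s/e,s])\le e^2V(s,t)/s$, summing over shells shows that \eqref{eq:Vbound} implies
\begin{equation}\label{eq:smallmom}
\int_{(0,s]}p^k\,c_t(dp)\le Cs^{k-\lambda}/t\qquad\text{for }\kappa/2\le k\le1.
\end{equation}

\subsection{Large clusters and an invariant set}
If $N_\mu(s)\le s^{1-\rho}$ for all $s$, then $\mu((s,\infty))\le s^{-\rho}$, and so
\begin{equation}\label{eq:largemom}
\int_{(s,\infty)}p^k\,\mu(dp)\le Cs^{k-\rho}\qquad\text{for }0\le k\le4\rho/5.
\end{equation}

\begin{lemma}\label{lem:tail}
There is $B'\ge1$, depending only on $M$, with the following property.
If a solution satisfies \eqref{eq:Vbound} and $N(s,t)\le s^{1-\rho}$ for all $s>0$ and $t>t_0\ge0$, then
\[
N(s,t_0)-N(s,t)\le\tfrac12B's^{1-3\rho/2}\big(L(t)^{\rho/2}-L(t_0)^{\rho/2}\big).
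\]
\end{lemma}
\begin{proof}
Let $\phi=\min\{s,\cdot\}$ and $p\le q$.
Then $-\Delta\phi(p,q)$ vanishes unless $q>s/2$, and it is at most $\min\{s,p\}$.
Hence $-\Delta\phi\le2s^{1-3\rho/2}(pq)^{3\rho/4}$.
By \eqref{eq:a1}, \eqref{eq:smallmom} and \eqref{eq:largemom}, we get $-\partial_tN\le Cs^{1-3\rho/2}$ at $t=1$.
Applying this to $t'\mapsto\cR_{t,L(t)}c_{tt'}$ gives
\[
-\partial_tN(s,t)\le Cs^{1-3\rho/2}L(t)^{\rho/2}/t.
\]
It remains to integrate in time.
\end{proof}

Let $\cY$ be the set of $\mu\in\cM$ such that, for all $s>0$,
\[
V_\mu(s)\le Bs^{1-\lambda},\qquad0\le s^{1-\rho}-N_\mu(s)\le B's^{1-3\rho/2}.
\]
This set is convex, and it contains the measure with $N_\mu(s)=\min\{s,s^{1-\rho}\}$.
By \eqref{eq:smallmom} and \eqref{eq:largemom}, we have $m_{\kappa/2}+m_{2\kappa}\le C$ on $\cY$, so $\cY$ is compact in $\cM$.

Given a solution, we write $\mu_t=\cR_{t,L(t)}c_t$. Then
\[
N_{\mu_t}(s)=L^{\rho-1}N(Ls,t),\qquad V_{\mu_t}(s)=L^{\rho-1}V(Ls,t),\qquad L=L(t).
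\]
Lemmas \ref{lem:small} and \ref{lem:tail} have two consequences.
\begin{itemize}
\item[(a)] If $\mu_{t_0}\in\cY$, then $\mu_t\in\cY$ for all $t\ge t_0$.
\item[(b)] If $c$ is a solution on $(0,\infty)$ with $N(s,0+)=s^{1-\rho}$, then $\mu_t\in\cY$ for all $t>0$.
\end{itemize}
For (b), apply Lemma \ref{lem:small} to $c_{t_0+\cdot}$ and let $t_0\to0$ to get \eqref{eq:Vbound}. Then apply Lemma \ref{lem:tail} and let $t_0\to0$ again.

Finally, we introduce the effective collision rate of a cluster of size $s$,
\[
\Lambda_\mu(s)=\int a(s,\hat s)\min\{1,\hat s/s\}\,\mu(d\hat s).
\]
For $\mu\in\cY$, the lower bound on $N_\mu$ at $s=(2B')^{2/\rho}$ gives $m_\kappa(\mu)\ge C^{-1}$.
Together with the moment bounds, this yields $r_0\in(0,1)$, depending only on $M$, such that $\mu([r_0,1/r_0])\ge r_0$. Therefore
\begin{equation}\label{eq:easy}
V_\mu(1)\ge C^{-1},\qquad\Lambda_\mu(s)\ge C^{-1}s^\alpha\quad\text{for }0<s\le1.
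\end{equation}
The moment bounds also give $\Lambda_\mu(s)\le C(1+s^{-2\kappa})$ for all $s>0$.

\section{The stability estimate}\label{S:stab}
For $0<\nu\le\frac1{10}$, define
\[
W(s)=\begin{cases}s^{-1-\nu},&s\le1,\\ s^{5\rho/4-2},&s\ge1,\end{cases}\qquad d(\mu,\tilde\mu)=\int W\,|N_\mu-N_{\tilde\mu}|\,ds.
\]
For $\mu,\tilde\mu\in\cY$, we have $|N_\mu-N_{\tilde\mu}|\le Cs^{1-\kappa}$ and $|N_\mu-N_{\tilde\mu}|\le B's^{1-3\rho/2}$.
Hence $d\le C$ on $\cY$, and $d$ is continuous by dominated convergence.
Since $\cY$ is compact, $d$ induces its topology.

\begin{proposition}\label{prop:stab}
There is $C_*$, depending only on $M$, such that the following holds when $C_*\eps\le\nu$.
Let $c,\tilde c$ be solutions on $[t_0,\infty)$, where $t_0>0$ and $\mu_{t_0},\tilde\mu_{t_0}\in\cY$.
Let $\gamma\ge0$ be such that $\Lambda_{\tilde\mu_t}\ge\gamma$ on $(0,1]$ for all $t\ge t_0$. Then
\[
d(\mu_t,\tilde\mu_t)\le(t/t_0)^\theta\,d(\mu_{t_0},\tilde\mu_{t_0}),\qquad\theta=\max\Big\{3M\nu-\frac\gamma{12},\,-\frac1{10}\Big\}.
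\]
\end{proposition}

\begin{proof}
Let $n=N-\tilde N$, $h=c_t-\tilde c_t$ and $\bar c=\frac12(c_t+\tilde c_t)$. Then
\[
E(t):=d(\mu_t,\tilde\mu_t)=\int L^{\rho-2}W(s/L)\,|n(s,t)|\,ds.
\]
We show that $tE'\le\theta E$.
The computation is invariant under scaling, so we write it at $t=1$, where $\bar c\in\cY$.

\smallskip
\emph{Step 1. The equation for $n$.}
Fix $z,\hat s>0$, and let
\[
\vartheta(s)=\min\{s,z\}+\min\{\hat s,z\}-\min\{s+\hat s,z\},\qquad\psi(s)=a(s,\hat s)\vartheta(s).
\]
By \eqref{eq:C}, $\partial_tn(z)=-\iint\psi(s)\,h(ds)\,\bar c(d\hat s)$. As a measure on $(0,\infty)$,
\[
\psi''=a\,(\delta_{z-\hat s}-\delta_z)+\big(2\,\partial_sa\,\mathbf 1_{\{s<z<s+\hat s\}}+\vartheta\,\partial_s^2a\big)\,ds.
\]
Its density is $O(s^{-1-\eps})$ at $0$ and $O(s^{-2+\eps})$ at infinity.
Since $\psi(0+)=0$ and $\psi'(\infty)=0$, we have $\psi(p)=-\int\min\{s,p\}\,\psi''(ds)$.
Fubini's theorem gives $-\int\psi\,dh=\int n\,\psi''(ds)$.
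Set $g(s)=a(s,\hat s)n(s)$ for $s>0$, and $g(s)=0$ for $s\le0$. We have shown that
\begin{equation}\label{eq:n}
\partial_tn(z)=\int\big[g(z-\hat s)-g(z)+e(z,\hat s)\big]\,\bar c(d\hat s),
\end{equation}
where, by \eqref{A2},
\[
|e(z,\hat s)|\le\eps\int|g(s)|\Big(\frac2s\mathbf 1_{\{s<z<s+\hat s\}}+\frac{\vartheta(s)}{s^2}\Big)ds.
\]
As a function of $z$, $\vartheta$ is the density of $p+q$ under Lebesgue measure on $[0,s]\times[0,\hat s]$. Hence
\begin{equation}\label{eq:e}
\int W(z)|e(z,\hat s)|\,dz\le\eps\int|g(s)|R(s,\hat s)\,ds,
\end{equation}
with
\[
R(s,\hat s)=\frac2s\int_s^{s+\hat s}W(z)\,dz+\frac1{s^2}\int_0^s\!\!\int_0^{\hat s}W(p+q)\,dq\,dp.
\]

\smallskip
\emph{Step 2. The error term.}
We claim that, with $C$ independent of $\nu$,
\begin{equation}\label{eq:R}
\int a(s,\hat s)R(s,\hat s)\,\bar c(d\hat s)\le CW(s)\Big(1+\frac{\Lambda_{\bar c}(s)}\nu\Big).
\end{equation}
The weight satisfies $\frac34\le-sW'/W\le2-\frac\rho2$.
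In particular, $W(z)\le4W(s)(s/z)^{2-\rho/2}$ for $z\le2s$.
This gives $R\le CW(s)(\hat s/s)^{\rho/2}$ for $\hat s\le s$.
By \eqref{A1} and \eqref{eq:smallmom}, these $\hat s$ contribute at most $CW(s)$ to \eqref{eq:R}.

For $\hat s>s$, split the double integral in $R$ at $q=s$ to get
\[
R\le CW(s)+\frac3s\int_s^{2\hat s}W(z)\,dz.
\]
If $s\ge1$, this is at most $CW(s)(\hat s/s)^{\rho/4}$.
By \eqref{eq:largemom}, the contribution to \eqref{eq:R} is at most $CW(s)s^{\lambda-\rho}\le CW(s)$.
If $s\le1$, then $1/s\le W(s)$, and so
\[
R\le CW(s)\big(\nu^{-1}+\hat s^{\rho/4}\mathbf 1_{\{\hat s>1/2\}}\big).
\]
The contribution is then at most $CW(s)(\Lambda_{\bar c}(s)/\nu+s^\alpha)$.
By \eqref{eq:easy}, the claim follows.

\smallskip
\emph{Step 3. Integrability.}
The total jump rate in \eqref{eq:n} may be infinite, so we check that Fubini's theorem applies.
Let $I(\hat s)=\int W(z)|g(z-\hat s)-g(z)|\,dz$.
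For $\hat s\ge1$, since $W$ is decreasing, $I(\hat s)\le2\int W|g|\le C\hat s^\eps$.

For $\hat s\le1$, use $|n|/s+|n'|\le2(N+\tilde N)/s$ to get
\[
|g(s)|/s+|g'(s)|\le C\hat s^{-\eps}\langle s\rangle^\eps\min\{s^{-\kappa},s^{-\rho}\}.
\]
Apply the bound on $g$ for $z\le2\hat s$, and the bound on $g'$ for $z>2\hat s$. This gives
\[
I(\hat s)\le C\hat s^{1-\nu-\kappa-2\eps}\le C\hat s^{1/2}.
\]
Thus $\int I\,d\bar c\le C$.
The error term is integrable by \eqref{eq:e}, \eqref{eq:R} and the upper bound on $\Lambda_{\bar c}$.
These bounds are locally uniform in time, so $E$ is locally absolutely continuous.

\smallskip
\emph{Step 4. Conclusion.}
For each $\hat s$,
\begin{align*}
\int W(z)\operatorname{sgn}n(z)\,[g(z-\hat s)-g(z)]\,dz&\le\int|g(s)|\,[W(s+\hat s)-W(s)]\,ds\\
&\le-\frac13\int|g(s)|\,W(s)\min\{1,\hat s/s\}\,ds.
\end{align*}
Here we used $1-(1+r)^{-3/4}\ge\frac13\min\{1,r\}$.
The time derivative of $L^{\rho-2}W(s/L)$ at $t=1$ is $b(s)W(s)$, where
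\[
b=\frac{\rho-1+\nu}{\rho-\lambda}\le2M\nu\quad\text{for }s<1,\qquad b=-\frac\rho{4(\rho-\lambda)}\le-\frac15\quad\text{for }s>1.
\]
Combining these estimates with \eqref{eq:n}, \eqref{eq:e} and \eqref{eq:R}, we obtain
\[
E'\le\int W|n|\Big[b-\frac13\Lambda_{\bar c}+C\eps\Big(1+\frac{\Lambda_{\bar c}}\nu\Big)\Big]ds.
\]
Take $C_*=6C$. The bracket is then at most $b+\frac16\nu-\frac16\Lambda_{\bar c}$.
Since $\Lambda_{\bar c}\ge\gamma/2$ on $(0,1]$, it is at most $\theta$.
\end{proof}

\section{Self-similar solutions}\label{S:ss}

\subsection{Existence}

\begin{proposition}\label{prop:exist}
If $C_*\eps\le\frac1{10}$, there is a solution on $(0,\infty)$ such that $\mu_t=f\in\cY$ for all $t>0$.
\end{proposition}
\begin{proof}
For $\mu\in\cY$, take a solution on $[1,\infty)$ with $c_1=\mu$, and set $\Phi_\tau\mu=\mu_{e^\tau}$.
By (a), $\Phi_\tau\mu\in\cY$.
Proposition \ref{prop:stab}, with $\gamma=0$ and $\nu=\frac1{10}$, shows that $\Phi_\tau$ is well defined and Lipschitz for $d$.
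By scaling it is a semigroup, and it is continuous in $\tau$.

The metric space $(\cY,d)$ is affinely isometric to a compact convex subset of $L^1(W\,ds)$.
By Schauder's theorem, $\Phi_{2^{-k}}$ has a fixed point for each $k$.
The sets of these fixed points are compact and nested, so they have a common element $f$.
By continuity, $\Phi_\tau f=f$ for all $\tau\ge0$.
The corresponding solution extends to $(0,\infty)$ by scaling.
\end{proof}

\subsection{A uniform lower bound on the collision rate}
In class I, the bound \eqref{eq:easy} degenerates as $s\to0$.
The oscillations found in \cite{MNV} also indicate long ranges of sizes that carry almost no mass.
The next proof shows that these ranges have logarithmic length $O(1/\alpha)$, over which the kernel changes only by a bounded factor.
An averaged lower bound for a fixed product kernel is in \cite{NV11}.
What we need here is uniformity in $\alpha$.

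\begin{proposition}\label{prop:lower}
There is $\gamma_0>0$, depending only on $M$, such that every $f$ as in Proposition \ref{prop:exist} satisfies $\Lambda_f\ge\gamma_0$ on $(0,1]$.
\end{proposition}
\begin{proof}
For $\alpha\le0$ this follows from \eqref{eq:easy}, so let $\alpha>0$ and $\beta\ge0$.
Write $\Lambda=\Lambda_f$ and $V=V_f$.
By \eqref{A1}, $a(p,q)\le M^2a(s,q)$ for $p\le s$. Together with \eqref{A2}, this gives
\begin{equation}\label{eq:mono}
a(p,q)\le M^2(1+p/s)^\eps a(s,q)\qquad\text{for all }p,q,s>0.
\end{equation}

\smallskip
\emph{Step 1. We show that $\Lambda\le C$.}
Fix $s$, and let $\phi(p)=\min\{p/s,(p/s)^\beta\}$. Along the self-similar solution, set
\[
I(t)=s^\lambda\int\phi\,dc_t,\qquad I_+(t)=s^\lambda\int_{(s,\infty)}\phi\,dc_t.
\]
By \eqref{eq:smallmom}, $I-I_+\le C/t$.
For $s<p\le q$, we have $-\Delta\phi(p,q)\ge\frac12(p/s)^\beta$ and $a(p,q)\ge M^{-1}s^\lambda(q/s)^\beta$.
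Elsewhere $-\Delta\phi\ge0$. Hence
\[
I'\le-\frac{I_+^2}{4M}\le-\frac1{4M}(I-C/t)_+^2.
\]
Integration over $[\frac12,1]$ gives $I(1)\le C$. By \eqref{A1}, $\Lambda(s)\le MI(1)$.

\smallskip
\emph{Step 2. An equation for the mass below a given size.}
Let $\xi(s)=-\partial_tV(s,1)/V(s)$ and $u(s)=sV'(s)/V(s)$.
Since $V(s,t)=L^{1-\rho}V(s/L)$,
\begin{equation}\label{eq:u}
u=1-\rho+(\rho-\lambda)\xi.
\end{equation}
Note that $u(s)$ is the mean of $p/s$ under the probability measure proportional to $pe^{-p/s}f(dp)$.
By \eqref{eq:V}, \eqref{eq:mono} and Jensen's inequality,
\[
\xi\le M^2\Lambda\,(1+u)^\eps.
\]
With Step 1 and \eqref{eq:u}, this gives $u\le1+C(1+u)^{1/2}$.
So $u\le C$, and therefore $\xi\le C_1\Lambda$ for some $C_1=C_1(M)$.

For $s=e^{-\sigma}$, define
\[
y(\sigma)=\log\frac{Bs^{1-\lambda}}{V(s)}.
\]
Then $y\ge0$ because $f\in\cY$, and $y(0)\le C$ by \eqref{eq:easy}.
By \eqref{eq:u}, $y'=(\rho-\lambda)(\xi-1)$.
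Hence there is $A=A(M)>0$ such that
\begin{equation}\label{eq:y}
y'\le A\quad\text{on }\mathbb R,\qquad y'(\sigma)\le-\frac1{4M}\quad\text{if }\Lambda(e^{-\sigma})\le\frac1{2C_1}.
\end{equation}

\smallskip
\emph{Step 3. We show that $y\le C/\alpha$ on $[0,\infty)$.}
Let $D\ge1$, $s=e^{-\sigma}$ and $s'=e^Ds$. We split the integral defining $\Lambda(s)$ into three parts.

For $\hat s>s'$, we have $a(s,\hat s)\le M^2e^{-\alpha D}a(s',\hat s)$, so this part is at most $Ce^{-\alpha D}$ by Step 1.
The part $\hat s\le s$ is at most $eMs^{\lambda-1}V(s)$.
The remaining range is covered by at most $1+D$ shells $(p/e,p]$ with $p\in[s,s']$.
In this range $a(s,\hat s)\le M\hat s^\lambda$, so each shell contributes at most $Cp^{\lambda-1}V(p)$. Thus
\[
\Lambda(e^{-\sigma})\le Ce^{-\alpha D}+CD\max_{[\sigma-D,\sigma]}e^{-y}.
\]
Take $D=D_1/\alpha$, where $D_1=D_1(M)$ is so large that $y(0)\le D$ and
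\[
Ce^{-D_1}+CDe^{-D}\le\frac1{2C_1}.
\]
If $y(\sigma)\ge(1+A)D$, then $y\ge D$ on $[\sigma-D,\sigma]$ by \eqref{eq:y}.
Hence $\Lambda(e^{-\sigma})\le1/(2C_1)$ and $y'(\sigma)<0$.
It follows that $y$ cannot reach the level $(1+A)D$ on $[0,\infty)$.

\smallskip
\emph{Step 4. Conclusion.}
Let $D_2=4M(1+A)D$. The product $\alpha D_2$ depends only on $M$.
If $0\le\sigma\le D_2$, then $\Lambda(e^{-\sigma})\ge C^{-1}e^{-\alpha D_2}$ by \eqref{eq:easy}.

If $\sigma>D_2$, there is $\sigma'\in[\sigma-D_2,\sigma]$ with $\Lambda(e^{-\sigma'})>1/(2C_1)$.
Otherwise, Step 3 and \eqref{eq:y} would give $y(\sigma)<0$.
Finally, \eqref{A1} implies
\[
\Lambda(s')\le M^2(s'/s)^\alpha\Lambda(s)\qquad\text{for }s'\ge s,
\]
as one checks separately for $\hat s\le s$, $s<\hat s\le s'$ and $\hat s>s'$.
Therefore $\Lambda(e^{-\sigma})\ge e^{-\alpha D_2}/(2C_1M^2)$.
\end{proof}

\section{Large time behavior}\label{S:large}
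We now fix
\[
\nu=\min\Big\{\frac1{10},\frac{\gamma_0}{48M}\Big\},\qquad\eps_0=\min\Big\{\frac\kappa{10},\frac\nu{C_*}\Big\},
\]
and assume that $\eps\le\eps_0$.
Let $f_\rho$ be given by Proposition \ref{prop:exist}.
By Propositions \ref{prop:stab} and \ref{prop:lower}, every solution with $\mu_{t_0}\in\cY$ satisfies
\begin{equation}\label{eq:decay}
d(\mu_t,f_\rho)\le C(t_0/t)^\nu\qquad\text{for }t\ge t_0.
\end{equation}

To treat general data, we need one more estimate, which can be used both forward and backward in time. Set
\[
J(s,t)=s^\lambda\int\min\{p/s,(p/s)^\kappa\}\,c_t(dp).
\]

\begin{lemma}\label{lem:J}
Every solution on $[0,\infty)$ satisfies
\begin{equation}\label{eq:J}
\max\{-s^{\lambda-1}\partial_tN,\,-\partial_tJ\}\le CJ\big(J+\sqrt{J/t}\big).
\end{equation}
Moreover, there is $j_0=j_0(M)>0$ such that, if $0<J(s,1)\le j_0$, then
\[
N(s,0)-N(s,1)\le Cs^{1-\lambda}J(s,1)^{3/2}.
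\]
\end{lemma}
\begin{proof}
After applying $\cR_{1,s}$, we may take $s=1$.
Let $\phi(p)$ be $\min\{p,1\}$ or $\min\{p,p^\kappa\}$.
For $p\le q$, the quantity $-\Delta\phi(p,q)$ vanishes unless $q>\frac12$, and it is at most $\min\{p,p^\kappa\}$.
By \eqref{eq:a1},
\[
-a\,\Delta\phi\le C\big(\min\{p,p^\kappa\}+p^{3/4}\mathbf 1_{\{p\le1\}}\big)\min\{q,q^\kappa\}.
\]
The Cauchy-Schwarz inequality and \eqref{eq:smallmom} give $\int_{(0,1]}p^{3/4}c_t(dp)\le C\sqrt{J/t}$.
This proves \eqref{eq:J}.

Suppose now that $0<J(1,1)\le j_0$.
Going backward from $t=1$, as long as $J\le2J(1,1)$ we have $-\partial_t\log J\le C(j_0+\sqrt{j_0/t})$.
If $j_0$ is small, the integral of the right side over $(0,1)$ is less than $\log2$.
So $J\le2J(1,1)$ on $[0,1]$, and we conclude by integrating \eqref{eq:J}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:tails}}]
\emph{Step 1. Part (i).}
The solution of Proposition \ref{prop:exist} has $N(s,t)=L^{1-\rho}N_{f_\rho}(s/L)$.
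This tends to $s^{1-\rho}$ as $t\to0$, because $f_\rho\in\cY$.
By (b), any solution with this initial trace has $\mu_{t_0}\in\cY$ for all $t_0>0$.
Letting $t_0\to0$ in \eqref{eq:decay} gives $\mu_t=f_\rho$.

\smallskip
\emph{Step 2. Regular variation is sufficient.}
Let $\ell(t)\to\infty$ satisfy $t\ell^{\lambda-1}N(\ell,0)\to1$.
A continuous function of this kind exists by Appendix \ref{A:rv}.
Take any $T_n\to\infty$, and set $c^n_t=\cR_{T_n,\ell(T_n)}c_{T_nt}$.
Then $N^n(s,0)\to s^{1-\rho}$.
By monotonicity and Potter's bound, for large $n$,
\[
N^n(s,t)\le N^n(s,0)\le2\max\{1,s^{1-\rho/2}\}.
\]
Together with \eqref{eq:smallmom}, this bounds $m_{\kappa/2}(c^n_{t_0})+m_{2\kappa}(c^n_{t_0})$ uniformly in $n$, for each $t_0>0$.
So Lemma \ref{lem:compact} applies with $\Psi=C(t_0)\min\{s^{1-\kappa/2},s^{1-2\kappa}\}$.
A diagonal subsequence converges to a solution on $(0,\infty)$.

The bound on $N^n$ also gives $J^n(s,t)\le C(s)$. By \eqref{eq:J},
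\[
0\le N^n(s,0)-N^n(s,t)\le C(s)\sqrt t\qquad\text{for }t\le1.
\]
Hence the limit has initial trace $s^{1-\rho}$.
By part (i), its value at $t=1$ is $f_\rho$.
Since $T_n$ was arbitrary, $\cR_{t,\ell(t)}c_t\to f_\rho$.

\smallskip
\emph{Step 3. Regular variation is necessary.}
Suppose that $\cR_{T,\ell(T)}c_T\to f_\rho$, and let $c^T_t=\cR_{T,\ell(T)}c_{Tt}$.
As $T\to\infty$, $J^T(s,1)$ converges to the corresponding quantity for $f_\rho$.
That limit is positive, and it is at most $Cs^{\lambda-\rho}$ by the bound on $N_{f_\rho}$ and \eqref{eq:largemom}.
For large $s$, Lemma \ref{lem:J} and the definition of $\cY$ therefore give
\[
\limsup_{T\to\infty}\big|s^{\rho-1}N^T(s,0)-1\big|\le Cs^{-\rho/3}.
\]
Fix $z\ge1$. With $r=s\ell(T)$, we have $N(zr,0)/N(r,0)=N^T(zs,0)/N^T(s,0)$.
Since $\ell$ is continuous and tends to infinity, $r$ takes all large values.
So every limit point of $N(zr,0)/N(r,0)$ as $r\to\infty$ equals $z^{1-\rho}(1+O(s^{-\rho/3}))$.
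Letting $s\to\infty$ completes the proof.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:attract}}]
Take $\rho=1$. Then $m_1(f_1)=N_{f_1}(\infty)=1$, and $f_1$ satisfies \eqref{eq:profile} by self-similarity.
Replacing $c_t$ by $c_{t/m}/m$, we may assume that $m=1$, so that $N\le1$.
Lemmas \ref{lem:small} and \ref{lem:tail} give
\begin{equation}\label{eq:mass}
0\le N(s,0)-N(s,t)\le\tfrac12B's^{-1/2}L(t)^{1/2}.
\end{equation}
Letting $s\to\infty$ shows that mass is conserved.

Since $N(s,0)\to1$, Theorem \ref{thm:tails} applies with $\ell=L$, and $\mu_t\to f_1$ in $\cM$.
The probability measures $s\mu_t(ds)$ thus converge vaguely to the probability measure $sf_1(ds)$.
They therefore converge against all bounded continuous functions, which is \eqref{eq:conv}.

If $m_{3/2}(c_0)<\infty$, then $1-N(s,0)\le m_{3/2}(c_0)s^{-1/2}$.
With \eqref{eq:mass}, this shows that $\mu_{t_0}\in\cY$ for large $t_0$.
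For $\phi=s\psi\in C_c^2((0,\infty))$,
\[
\int\phi\,d(\mu_t-f_1)=-\int\phi''\,(N_{\mu_t}-N_{f_1})\,ds,
\]
and the rate follows from \eqref{eq:decay}.
\end{proof}

\appendix
\section{Regular variation}\label{A:rv}
A positive measurable function $g$ is regularly varying at infinity with index $k$ if $g(zr)/g(r)\to z^k$ as $r\to\infty$, for every $z\ge1$.
The limit then holds for all $z>0$.
We used two standard facts from \cite[Chapter 1]{BGT}.

The first is Potter's bound. For all $A>1$ and $\delta>0$, we have $g(zr)\le Az^{k+\delta}g(r)$ for all $z\ge1$ and all sufficiently large $r$.

The second is the existence of an asymptotic inverse. If $k>0$, there is a continuous function $\ell(t)\to\infty$ with $g(\ell(t))/t\to1$.
We applied this to $g(r)=r^{1-\lambda}/N(r,0)$, which has index $\rho-\lambda>0$.

\begin{thebibliography}{99}
\bibitem{Ald} D. Aldous, Deterministic and stochastic models for coalescence (aggregation and coagulation): a review of the mean-field theory for probabilists, \emph{Bernoulli} 5 (1999), 3--48.
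\bibitem{BLL} J. Banasiak, W. Lamb, Ph. Lauren\c{c}ot, \emph{Analytic Methods for Coagulation-Fragmentation Models}, CRC Press, 2019.
\bibitem{BGT} N. Bingham, C. Goldie, J. Teugels, \emph{Regular Variation}, Cambridge University Press, 1987.
\bibitem{CLT} J. Ca\~nizo, B. Lods, S. Throm, Contractivity for Smoluchowski's coagulation equation with solvable kernels, arXiv:2003.11848.
\bibitem{CM} J. Ca\~nizo, S. Mischler, Regularity, local behavior and partial uniqueness for self-similar profiles of Smoluchowski's coagulation equation, \emph{Rev. Mat. Iberoam.} 27 (2011), 803--839.
\bibitem{CT} J. Ca\~nizo, S. Throm, The scaling hypothesis for Smoluchowski's coagulation equation with bounded perturbations of the constant kernel, arXiv:1910.08015.
\bibitem{vDE} P. van Dongen, M. Ernst, Scaling solutions of Smoluchowski's coagulation equation, \emph{J. Stat. Phys.} 50 (1988), 295--329.
\bibitem{EMR} M. Escobedo, S. Mischler, M. Rodriguez Ricard, On self-similarity and stationary problem for fragmentation and coagulation models, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 22 (2005), 99--125.
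\bibitem{FL05} N. Fournier, Ph. Lauren\c{c}ot, Existence of self-similar solutions to Smoluchowski's coagulation equation, \emph{Comm. Math. Phys.} 256 (2005), 589--609.
\bibitem{FL06} N. Fournier, Ph. Lauren\c{c}ot, Well-posedness of Smoluchowski's coagulation equation for a class of homogeneous kernels, \emph{J. Funct. Anal.} 233 (2006), 351--379.
\bibitem{Lau} Ph. Lauren\c{c}ot, Uniqueness of mass-conserving self-similar solutions to Smoluchowski's coagulation equation with inverse power law kernels, arXiv:1801.08308.
\bibitem{MNV} J. B. McLeod, B. Niethammer, J. Vel\'azquez, Asymptotics of self-similar solutions to coagulation equations with product kernel, \emph{J. Stat. Phys.} 144 (2011), 76--100.
\bibitem{MP} G. Menon, R. Pego, Approach to self-similarity in Smoluchowski's coagulation equations, \emph{Comm. Pure Appl. Math.} 57 (2004), 1197--1232.
\bibitem{MTV} H. Mitake, H. V. Tran, T.-S. Van, Large time behavior for a Hamilton-Jacobi equation in a critical Coagulation-Fragmentation model, arXiv:2004.13619.
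\bibitem{NTVa} B. Niethammer, S. Throm, J. Vel\'azquez, Self-similar solutions with fat tails for Smoluchowski's coagulation equation with singular kernels, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 33 (2016), 1223--1257.
\bibitem{NTVb} B. Niethammer, S. Throm, J. Vel\'azquez, A revised proof of uniqueness of self-similar profiles to Smoluchowski's coagulation equation for kernels close to constant, arXiv:1510.03361.
\bibitem{NV11} B. Niethammer, J. Vel\'azquez, Optimal bounds for self-similar solutions to coagulation equations with product kernel, \emph{Comm. Partial Differential Equations} 36 (2011), 2049--2061.
\bibitem{NV13} B. Niethammer, J. Vel\'azquez, Self-similar solutions with fat tails for Smoluchowski's coagulation equation with locally bounded kernels, \emph{Comm. Math. Phys.} 318 (2013), 505--532.
\bibitem{Nor} J. Norris, Smoluchowski's coagulation equation: uniqueness, nonuniqueness and a hydrodynamic limit for the stochastic coalescent, \emph{Ann. Appl. Probab.} 9 (1999), 78--109.
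\bibitem{Th17} S. Throm, Uniqueness of fat-tailed self-similar profiles to Smoluchowski's coagulation equation for a perturbation of the constant kernel, arXiv:1704.01949.
\bibitem{Th19} S. Throm, Stability and uniqueness of self-similar profiles in $L^1$ spaces for perturbations of the constant kernel in Smoluchowski's coagulation equation, arXiv:1902.10000.
\bibitem{TV} H. V. Tran, T.-S. Van, Coagulation-Fragmentation equations with multiplicative coagulation kernel and constant fragmentation kernel, \emph{Comm. Pure Appl. Math.} 75 (2022), 1292--1331.
\bibitem{Van} T.-S. Van, A convexity-type invariant for the critical coagulation-fragmentation Hamilton-Jacobi equation, arXiv:2607.02293.
\bibitem{Zol} V. M. Zolotarev, Ideal metrics in the problem of approximating distributions of sums of independent random variables, \emph{Theory Probab. Appl.} 22 (1977), 433--449.
\end{thebibliography}

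\end{document}
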